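# Orbit equivalence rigidity for groups of toral automorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every stable orbit equivalence between two strongly irreducible, proximal groups of toral automorphisms is an affine conjugacy, up to moving points along their orbits. No higher rank or property (T) hypothesis is needed, and the groups may be free. In particular:

1. The orbit equivalence relation of $\mathrm{SL}_2(\mathbb Z)$ on $\mathbb T^2$ has outer automorphism group of order two.
2. Among non-amenable groups $\Gamma<\mathrm{GL}_2(\mathbb Z)$, the II₁ factor $L(\mathbb Z^2\rtimes\Gamma)$ determines $\Gamma$ up to conjugacy in $\mathrm{GL}_2(\mathbb Z)$.

## 1. Introduction

This paper concerns **orbit equivalence** of probability measure preserving actions of countable groups. Two actions are orbit equivalent if some isomorphism of the measure spaces carries orbits onto orbits. How much such a map remembers depends on the group. By Dye [Dy59] and Ornstein and Weiss [OW80], all free ergodic actions of infinite amenable groups are orbit equivalent. For lattices in higher rank simple Lie groups, Zimmer [Zi80] and Furman [Fu99] showed that orbit equivalence often forces conjugacy.

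Free groups lie in between. They have uncountably many inequivalent actions [GP05]. Yet a free generator can be replaced by any transformation with the same orbits, so their actions are very flexible. For instance, all nontrivial Bernoulli shifts of a given finitely generated free group are orbit equivalent [Bo11].

We consider the action of a group $\Gamma<\mathrm{GL}_n(\mathbb Z)$ on $\mathbb T^n=\mathbb R^n/\mathbb Z^n$ with Haar measure, and write $\mathcal R_\Gamma$ for its orbit equivalence relation. The group of automorphisms of $\mathcal R_\Gamma$, modulo those preserving almost every orbit, is denoted $\mathrm{Out}(\mathcal R_\Gamma)$. For $\Gamma=\mathrm{SL}_n(\mathbb Z)$ with $n\ge3$, Furman [Fu05] computed this group using cocycle superrigidity.

For $n=2$ cocycle superrigidity fails, but the example is a central one. Popa [Po06] combined relative property (T) with Gaboriau's $\ell^2$-Betti numbers [Ga02] to show that $L(\mathbb Z^2\rtimes\mathrm{SL}_2(\mathbb Z))$ has trivial fundamental group. Relative property (T) holds for every non-amenable $\Gamma<\mathrm{SL}_2(\mathbb Z)$ by Burger [Bu91], and it implies that $\mathrm{Out}(\mathcal R_\Gamma)$ is countable [Po06]. These results leave two questions open, and to our knowledge neither has been answered.

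- What is $\mathrm{Out}(\mathcal R_{\mathrm{SL}_2(\mathbb Z)})$?
- Can two different embeddings of the same free group, in $\mathrm{SL}_2(\mathbb Z)$ or in $\mathrm{SL}_n(\mathbb Z)$ for varying $n$, give isomorphic relations or factors?

Betti numbers do not see the embedding, and countability arguments do not decide any particular pair.

Our results are in the spirit of the work of Lindenstrauss and Wei [LW25] on time changes of unipotent flows (see [NW26] for an extension). Time change is also a very flexible relation. Nevertheless they show that, outside the loosely Kronecker case, an equivalence between two *algebraic* systems is algebraic up to a shift along orbits. They compare nearby orbits in the covering group, renormalize the equivalence, and identify the limit by Ratner's theorem. We answer both questions by an argument with a similar outline.

We need some definitions. Let $n\ge2$. A group $\Gamma<\mathrm{GL}_n(\mathbb Z)$ is **strongly irreducible** if no finite index subgroup preserves a proper nonzero subspace of $\mathbb R^n$. It is **proximal** if some element has a simple eigenvalue whose modulus exceeds that of all the others. We call $\Gamma$ **admissible** if it has both properties. Examples are:

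- all non-amenable subgroups of $\mathrm{GL}_2(\mathbb Z)$, and their images in the symmetric power representations;
- all Zariski dense subgroups of $\mathrm{SL}_n(\mathbb Z)$ or $\mathrm{Sp}_{2g}(\mathbb Z)$.

A **stable orbit equivalence** between actions of $\Gamma_1$ and $\Gamma_2$ is a bimeasurable, measure class preserving bijection $\psi:A_1\to A_2$ between sets of positive measure such that
$$x'\in\Gamma_1x\iff\psi(x')\in\Gamma_2\psi(x)\qquad(x,x'\in A_1).$$

**Theorem 1.1.** *For $i=1,2$ let $\Gamma_i<\mathrm{GL}_{n_i}(\mathbb Z)$ be admissible, and let $\psi:A_1\to A_2$ be a stable orbit equivalence between the actions $\Gamma_i\curvearrowright\mathbb T^{n_i}$. Then $n_1=n_2=n$, and there are $M\in\mathrm{GL}_n(\mathbb Z)$ and a $\Gamma_2$-fixed point $q\in\mathbb T^n$ such that*
$$M\Gamma_1M^{-1}=\Gamma_2,\qquad \psi(x)\in\Gamma_2\,(Mx+q)\quad\text{for a.e. }x\in A_1.$$
*In particular $A_1$ and $A_2$ have the same measure.*

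**Corollary 1.2.** *Let $\Gamma<\mathrm{GL}_n(\mathbb Z)$ be admissible. Let $N(\Gamma)$ be its normalizer in $\mathrm{GL}_n(\mathbb Z)$ and $\mathrm{Fix}(\Gamma)$ its group of fixed points in $\mathbb T^n$. Then $\mathcal R_\Gamma$ has trivial fundamental group, and*
$$\mathrm{Out}(\mathcal R_\Gamma)\cong\mathrm{Fix}(\Gamma)\rtimes\big(N(\Gamma)/\Gamma\big).$$
*This group has order two for $\mathrm{SL}_2(\mathbb Z)$ and is trivial for $\mathrm{GL}_2(\mathbb Z)$.*

**Corollary 1.3.** *Let $\Gamma_i<\mathrm{GL}_{n_i}(\mathbb Z)$ be admissible, with $\Gamma_1$ isomorphic to a subgroup of a word hyperbolic group, and let $t>0$. Then*
$$L(\mathbb Z^{n_1}\rtimes\Gamma_1)\cong L(\mathbb Z^{n_2}\rtimes\Gamma_2)^t$$
*if and only if $t=1$, $n_1=n_2$, and the two groups are conjugate in $\mathrm{GL}_{n_1}(\mathbb Z)$.*

For example, the free groups generated by $\left(\begin{smallmatrix}1&k\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\k&1\end{smallmatrix}\right)$, $k\ge2$, give pairwise non-isomorphic factors. So do the groups $\mathbb Z^{2k}\rtimes\mathrm{SL}_2(\mathbb Z)$ defined by the odd symmetric powers, whose factors all have the same Betti numbers.

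Actions of free groups whose relation has trivial outer automorphism group were shown to exist by Popa and Vaes [PV10] and by Gaboriau [Ga11]. The closest precedent for Theorem 1.1 that we know is Ioana's rigidity theorem for profinite actions with spectral gap [Io16], which also applies to free groups. It relies on a compact group of translations commuting with the action, and toral automorphisms have no such symmetry.

Theorem 1.1 compares two toral actions. It is not a superrigidity statement, and for free groups it could not be one.

## 2. Overview of the argument

Extend $\psi$ to the whole torus and write $\psi(\gamma x)=c(\gamma,x)\psi(x)$. We know nothing about the cocycle $c$ beyond measurability.

As in [LW25], we start from two nearby points $x$ and $x+v$. By Lusin's theorem their images are usually close, so they differ by a short vector $F(x,v)$ in the universal cover. For fixed $\gamma$, the cocycle usually takes the same value at both points. Hence, with probability tending to one as $v\to0$,
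$$F(\gamma x,\gamma v)=c(\gamma,x)F(x,v).$$

Dilations of $v$ commute with $\Gamma_1$. They take over the renormalizing role of the diagonal subgroup in [LW25]. We have no control on the length of $F(x,v)$, so we keep only its direction. The Main Lemma says that this direction converges, along a set of scales of density one, to a limit $\beta_x([v])$. This holds for directions $[v]$ that are typical for a stationary measure of $\Gamma_1$.

Next we magnify $\psi$ around a typical point. The magnified maps send segments of direction $b$ to segments of direction nearly $\beta_x(b)$. They therefore send parallelograms nearly to parallelograms, and a subsequence converges to an affine map. The stationary measure may be singular, so only a thin set of directions is available. The delicate point is to show that the magnified maps can be normalized at all.

The linear part $L_x$ of the limit satisfies
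$$L_{\gamma x}=\pm c(\gamma,x)L_x\gamma^{-1}.$$
This produces an invariant measure on a homogeneous space of finite volume. The theorem of Benoist and Quint then shows that $\psi$ is affine on a set of positive measure.

Several ingredients are borrowed.

- The proof of Proposition 5.2 adapts arguments of Furstenberg [Fur63] and Guivarc'h and Raugi [GR85] to cocycles; compare [BF14].
- Magnifying at a typical point is famili from proofs of Mostow rigidity [Tu85].
- The use of measure classification at the end follows Furman [Fu99].
- The appendix combines the self-correction argument of [BLR93] with Hyers' stability argument [Hy41].

### 2.1. Reader's guide

Section 3 collects preliminaries, and §4 studies nearby orbits. The Main Lemma is proved in §5, and the renormalization is carried out in §6. Section 7 completes the proofs. Appendix A contains a lemma on almost affine maps that is used in §6.

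## 3. Notations and preliminaries

### 3.1. Convergence in measure

We replace a σ-finite measure by an equivalent probability $\mathbf P$ whenever convenient. We write $f_j=o(1)$ if $f_j\to0$ in measure. We write $f_j=O(1)$ if
$$\lim_{R\to\infty}\limsup_j\mathbf P(|f_j|>R)=0.$$
Both notions depend only on the measure class. They pass from $f_j$ to $f_j\circ T$ if $T$ is **nonsingular**, meaning that preimages of null sets are null. They also pass back if $T$ carries one measure class onto the other.

We use two standard facts about a measurable map $f$ into a separable metric space.

- **(L)** If $f$ is defined on a torus, then $f(\cdot+v)\to f$ in measure as $v\to0$.
- **(P)** If $T$ preserves a probability measure, then for a.e. $z$ we have $f(T^kz)\to f(z)$ along some sequence $k\to\infty$.

We write $\Delta_vf(y)=f(y+v)-f(y)$.

### 3.2. Admissible groups

Let $V=\mathbb R^n$, and let $\angle$ be the angle metric on $\mathbb P(V)$. A measure on $\mathbb P(V)$ is **proper** if every hyperplane is null. For each line $b$ we choose measurably a unit vector $v_b\in b$.

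Suppose that $g_k\in\mathrm{GL}(V)$, that $g_k/\|g_k\|\to\pi$, and that probability measures $\eta_k$ on $\mathbb P(V)$ converge to $\eta$. The convergence $g_k\to\pi$ of projective maps is locally uniform off $\mathbb P(\ker\pi)$. Therefore
$$\eta(\mathbb P(\ker\pi))=0\quad\Longrightarrow\quad (g_k)_*\eta_k\to\pi_*\eta. \tag{3.1}$$

An admissible group contains an element $\rho$ such that $\rho^k/\|\rho^k\|$ converges to a map of rank one. We denote the image of this map by $\ell^+$ and its kernel by $H^-$.

**Lemma 3.1.** *Let $\Gamma$ be admissible, and let $\mathbf G$ be the identity component of its Zariski closure.*

*(a) For $0<d<n$, there is no $\Gamma$-invariant probability measure on the Grassmannian $\mathrm{Gr}_d(V)$.*

*(b) The action of $\Gamma$ on $\mathbb T^n$ is essentially free. A group of affine automorphisms of an $n$-torus with strongly irreducible linear part acts ergodically.*

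*(c) The group $\mathbf G$ is semisimple, has no compact factor, and is irreducible on $V\otimes\mathbb C$. Some finitely generated subgroup of $\Gamma$ has Zariski closure $\mathbf G$.*

*Proof.* (a) Suppose such a measure exists. Almost every subspace $S$ is recurrent under $\rho$, so either $\ell^+\subset S$ or $S\subset H^-$. The same holds for every conjugate of $\rho$. Thus for a.e. $S$, the group $\Gamma\cap\mathbf G$ is covered by the Zariski closed sets
$$\{g:g\ell^+\subset S\}\quad\text{and}\quad\{g:S\subset gH^-\}.$$
Since $\mathbf G$ is an irreducible variety, one of them contains $\mathbf G$. Then $\sum_g g\ell^+$ or $\bigcap_g gH^-$ is a proper nonzero $\mathbf G$-invariant subspace. This contradicts strong irreducibility.

(b) The fixed set of a nontrivial automorphism is null. For an invariant function, the modulus of the Fourier coefficients is constant on orbits of characters. By strong irreducibility, all nonzero characters have infinite orbits.

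(c) The group $\mathbf G$ acts irreducibly on $V$, so it is reductive. After taking a power, assume $\rho\in\mathbf G(\mathbb R)^0$. An endomorphism commuting with $\mathbf G$ preserves $\ell^+$, so it has a real eigenvalue and is a scalar. This gives irreducibility over $\mathbb C$. It also shows that the center consists of scalars of determinant one, so $\mathbf G$ is semisimple.

Let $K$ be a compact connected factor. Write $\rho=kg$ with $k\in K$ and $g$ centralizing $K$. Letting $j\to\infty$ along a sequence with $k^j\to e$, we see that $K$ commutes with $\lim\rho^j/\|\rho^j\|$. So $K$ preserves $\ell^+$, and hence fixes it pointwise. The space of $K$-fixed vectors is $\mathbf G$-invariant, so $K$ is trivial.

The last assertion follows from [Ti72, Theorem 3]. ∎

### 3.3. Stationary measures

Fix a probability measure $p$ with full support on an admissible group $\Gamma$. For $\omega=(\gamma_1,\gamma_2,\dots)$ with law $p^{\mathbb N}$, put $\omega_k=\gamma_1\cdots\gamma_k$.

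**Theorem 3.2** (Furstenberg, Guivarc'h–Raugi; see [BQ16, Chapter 4]). *There is a unique probability $\nu$ on $\mathbb P(V)$ with $\nu=\sum_\gamma p(\gamma)\gamma_*\nu$. It is proper. Almost surely $(\omega_k)_*\nu$ converges to a Dirac mass $\delta_{b(\omega)}$, and $b(\omega)$ has law $\nu$.*

No moment condition is needed here. Since $\gamma_*\nu\le p(\gamma)^{-1}\nu$, every $\gamma$ preserves the class of $\nu$.

Let $h$ be bounded and measurable. Then $\int h(\omega_kb)\,d\nu(b)$ is the conditional expectation of $h(b(\omega))$ given $\gamma_1,\dots,\gamma_k$. Martingale convergence, applied to $|h-a|$ for rational $a$, gives
$$\int|h(\omega_kb)-h(b(\omega))|\,d\nu(b)\to0\quad\text{a.s.}$$
Hence, almost surely,
$$\int h(\omega_k\gamma b)\,d\nu(b)\to h(b(\omega))\qquad\text{for every }\gamma\in\Gamma. \tag{3.2}$$

### 3.4. Invariant measures

We need the following case of [BQ13, Theorem 1.1].

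**Theorem 3.3** (Benoist–Quint). *Let $\mathcal G$ be a real Lie group and $\mathcal D<\mathcal G$ a lattice. Let $\Gamma<\mathcal G$ be finitely generated, and suppose that the Zariski closure of $\mathrm{Ad}\,\Gamma$ is Zariski connected, semisimple and without compact factors. Then every ergodic $\Gamma$-invariant probability measure on $\mathcal G/\mathcal D$ is carried by a single orbit of its stabilizer in $\mathcal G$.*

## 4. Orbit equivalence and nearby orbits

### 4.1. Assumptions

The following setting is fixed for the rest of the paper.

- The groups $\Gamma_i$ and the map $\psi:A_1\to A_2$ are as in Theorem 1.1.
- We put $V_i=\mathbb R^{n_i}$ and $X_i=\mathbb T^{n_i}$, with Haar probability $m_i$.
- The measures $p$ and $\nu$ are those of §3.3 for $\Gamma_1$, and $B=\mathbb P(V_1)$ carries the measure $\nu$.

Choose measurably $\gamma_x\in\Gamma_1$ with $\gamma_xx\in A_1$, taking $\gamma_x=e$ on $A_1$. Extend $\psi$ to $X_1$ by $\psi(x)=\psi(\gamma_xx)$. The extension is nonsingular, and on an invariant conull set
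$$x'\in\Gamma_1x\iff\psi(x')\in\Gamma_2\psi(x). \tag{4.1}$$
We keep the notation $\psi^{-1}:A_2\to A_1$ for the inverse of the original map. By freeness, the equation $\psi(\gamma x)=c(\gamma,x)\psi(x)$ defines a cocycle $c:\Gamma_1\times X_1\to\Gamma_2$.

**Lemma 4.1.** *Let $0<d<n_2$. There is no measurable map $\mathcal S$ from $X_1$ to the nonempty finite subsets of $\mathrm{Gr}_d(V_2)$ such that $\mathcal S(\gamma x)=c(\gamma,x)\mathcal S(x)$ a.e. for all $\gamma$.*

*Proof.* Given such a map, the formula $\mathcal S'(\lambda\psi(x))=\lambda\mathcal S(x)$, for $\lambda\in\Gamma_2$ and $x\in A_1$, defines a $\Gamma_2$-equivariant map on $X_2$. Integrating the uniform measures on the sets $\mathcal S'(y)$ contradicts Lemma 3.1(a). ∎

### 4.2. Displacements

For $x\in X_1$ and $v\in V_1$, let $F(x,v)\in[-\frac12,\frac12)^{n_2}$ be the representative of $\psi(x+v)-\psi(x)$.

**Lemma 4.2.** *(a) If $v\notin\mathbb Z^{n_1}$, then $F(x,v)\ne0$ for a.e. $x$.*

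*(b) $F(\cdot,v)\to0$ in measure as $v\to0$.*

*(c) For each $\gamma\in\Gamma_1$,*
$$m_1\{x:F(\gamma x,\gamma v)\ne c(\gamma,x)F(x,v)\}\to0\quad\text{as }v\to0.$$

*Proof.* By (4.1), $F(x,v)=0$ implies $x+v=\gamma x$ for some $\gamma$, and necessarily $\gamma\neq e$. Each such equation defines a null set. This proves (a), and (b) is (L).

For (c), apply (L) to $c(\gamma,\cdot)$, which takes values in a discrete set. With probability tending to one, $c(\gamma,x+v)=c(\gamma,x)$. In that case $c(\gamma,x)F(x,v)$ represents $\psi(\gamma x+\gamma v)-\psi(\gamma x)$. By (b) this vector tends to zero in measure, so with probability tending to one it equals $F(\gamma x,\gamma v)$. ∎

## 5. Main Lemma

### 5.1. Statement and a first reduction

**Lemma 5.1 (Main Lemma).** *There is a measurable map $(x,b)\mapsto\beta_x(b)$ from $X_1\times B$ to $\mathbb P(V_2)$ with the following properties.*

*(a) For every $\gamma\in\Gamma_1$, we have $\beta_{\gamma x}(\gamma b)=c(\gamma,x)\beta_x(b)$ a.e.*

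*(b) For a.e. $x$, the measure $(\beta_x)_*\nu$ is proper.*

*(c) The function*
$$\mathrm{err}(s)=\sum_\pm\iint\angle\big([F(x,\pm e^{-s}v_b)],\,\beta_x(b)\big)\,dm_1(x)\,d\nu(b)$$
*satisfies $\frac1T\int_T^{2T}\mathrm{err}(s)\,ds\to0$ as $T\to\infty$.*

A **kernel** is a measurable map $\kappa:X_1\times B\to\mathrm{Prob}(\mathbb P(V_2))$. It is **equivariant** if, for every $\gamma$,
$$\kappa(\gamma x,\gamma b)=c(\gamma,x)_*\kappa(x,b)\quad\text{a.e.}$$

**Proposition 5.2.** *Let $\kappa$ be an equivariant kernel. Then $\bar\kappa(x)=\int\kappa(x,b)\,d\nu(b)$ is proper for a.e. $x$, and $\kappa(x,b)$ is a Dirac mass for a.e. $(x,b)$.*

*Proof of Lemma 5.1 assuming Proposition 5.2.* Kernels form a weak\* compact metrizable subset of the dual of $L^1(X_1\times B;C(\mathbb P(V_2)))$. By Lemma 4.2(a) we may define
$$\kappa_T(x,b)=\frac1{2T}\sum_\pm\int_T^{2T}\delta_{[F(x,\pm e^{-s}v_b)]}\,ds .$$

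Fix $\gamma$. We have $\gamma v_b=\pm e^{a(b)}v_{\gamma b}$ with $a$ bounded. Shifting $s$ by $a(b)$ changes the average by $O(1/T)$ in total variation. Together with Lemma 4.2(c), this gives
$$\iint\big\|\kappa_T(\gamma x,\gamma b)-c(\gamma,x)_*\kappa_T(x,b)\big\|_{\mathrm{TV}}\,dm_1\,d\nu\to0 .$$
Both operations applied here to $\kappa_T$ are weak\* continuous. For the first, this uses that $\gamma$ preserves the class of $\nu$.

Hence every limit point of $\kappa_T$ is equivariant, and so is Dirac valued by Proposition 5.2. The average of two limit points is also equivariant and so also Dirac valued. Therefore there is only one limit point, say $\delta_{\beta_x(b)}$.

Properties (a) and (b) now hold. Testing the convergence against the function $\angle(\cdot,\beta_x(b))$ gives (c). ∎

### 5.2. Proof of Proposition 5.2

For $\gamma\in\Gamma_1$ put
$$\bar\kappa_\gamma(x)=\int\kappa(x,\gamma b)\,d\nu(b)=c(\gamma,\gamma^{-1}x)_*\,\bar\kappa(\gamma^{-1}x). \tag{5.1}$$
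Since $\nu$ is stationary, $\bar\kappa(x)=\sum_\gamma p(\gamma)\bar\kappa_\gamma(x)$.

**Step 1: $\bar\kappa(x)$ is proper.** Let $d$ be minimal such that, for a set of $x$ of positive measure, $\bar\kappa(x)$ charges a $d$-dimensional subspace. Suppose that $d<n_2$.

For a.e. $x$, distinct $d$-dimensional subspaces meet in $\bar\kappa(x)$-null sets. So their largest mass $\mu(x)$ is attained. When $\mu(x)>0$, the set $\mathcal S(x)$ of subspaces attaining it is finite.

Stationarity gives
$$\mu(x)\le\sum_\gamma p(\gamma)\mu(\gamma^{-1}x),$$
and integrating shows that equality holds a.e. By strict convexity of the $L^2$ norm, $\mu$ is $\Gamma_1$-invariant. It is therefore a positive constant.

If $S\in\mathcal S(x)$, then $\mu$ is the $p$-average of the numbers $\bar\kappa_\gamma(x)(S)$, each of which is at most $\mu$. So all of them equal $\mu$, and
$$\mathcal S(x)\subset c(\gamma,\gamma^{-1}x)\,\mathcal S(\gamma^{-1}x)\qquad\text{for every }\gamma.$$
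Using $\gamma^{-1}$ in place of $\gamma$ gives equality. This contradicts Lemma 4.1. By (5.1), all the measures $\bar\kappa_\gamma(x)$ are also proper.

**Step 2: for a.e. $x$, the lines $\ell$ with $\delta_\ell$ in the closure of $\{\bar\kappa_\gamma(x):\gamma\in\Gamma_1\}$ span $V_2$.** Take $\rho\in\Gamma_2$ and $\ell^+$ as in §3.2. Put $f=\bar\kappa\circ\psi^{-1}$ on $A_2$, and give $f$ an isolated extra value outside $A_2$.

Let $y=\psi(x)$, and let $\lambda\in\Gamma_2$ satisfy $\lambda^{-1}y\in A_2$. By (4.1), $\psi^{-1}(\lambda^{-1}y)=\gamma^{-1}x$ for some $\gamma$. Then $c(\gamma,\gamma^{-1}x)=\lambda$, so (5.1) gives
$$\lambda_*f(\lambda^{-1}y)=\bar\kappa_\gamma(x). \tag{5.2}$$

By (P), there is a sequence $k\to\infty$ along which $\rho^{-k}\lambda^{-1}y\in A_2$ and $f(\rho^{-k}\lambda^{-1}y)\to f(\lambda^{-1}y)$. The limit is proper, so (3.1) gives
$$(\lambda\rho^k)_*f(\rho^{-k}\lambda^{-1}y)\to\delta_{\lambda\ell^+}.$$
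By (5.2), applied with $\lambda\rho^k$, every term of this sequence has the form $\bar\kappa_\gamma(x)$.

Finally, consider
$$S(y)=\operatorname{span}\{\lambda\ell^+:\lambda^{-1}y\in A_2\}.$$
This subspace depends $\Gamma_2$-equivariantly on $y\in X_2$ and is nonzero a.e. Its law is an invariant measure on a Grassmannian, so $S(y)=V_2$ a.e. by Lemma 3.1(a).

**Step 3: $\kappa$ is Dirac valued.** Let $(x,\omega)$ be typical for $m_1\times p^{\mathbb N}$. Put $x_k=\omega_k^{-1}x$ and $g_k=c(\omega_k,x_k)$. Apply (3.2) to the integrals of a countable dense set of test functions against $\kappa(x,\cdot)$. With equivariance, this gives
$$(g_k)_*\bar\kappa_\gamma(x_k)=\bar\kappa_{\omega_k\gamma}(x)\to\kappa(x,b(\omega))\qquad\text{for all }\gamma.$$

The map $(x,\omega)\mapsto(\gamma_1^{-1}x,(\gamma_2,\gamma_3,\dots))$ preserves $m_1\times p^{\mathbb N}$. By (P), there is a subsequence along which $\bar\kappa_\gamma(x_k)\to\bar\kappa_\gamma(x)$ for all $\gamma$ simultaneously. We may also assume that $g_k/\|g_k\|\to\pi$. By Step 1 and (3.1),
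$$\pi_*\bar\kappa_\gamma(x)=\kappa(x,b(\omega))\qquad\text{for all }\gamma.$$

By Step 2, some sequence of measures $\bar\kappa_\gamma(x)$ converges to $\delta_\ell$ with $\ell\not\subset\ker\pi$. Hence $\kappa(x,b(\omega))=\delta_{\pi\ell}$. Since $(x,b(\omega))$ has law $m_1\times\nu$, the proof is complete. ∎

## 6. Renormalization

Write $\mathrm{SL}_n^\pm(\mathbb R)$ for the group of matrices of determinant $\pm1$. The aim of this section is the following.

**Theorem 6.1.** *We have $n_1=n_2=n$. There is a measurable map $x\mapsto L_x$ from $X_1$ to $\mathrm{SL}_n^\pm(\mathbb R)$ such that, for every $\gamma\in\Gamma_1$,*
$$L_{\gamma x}=\pm c(\gamma,x)L_x\gamma^{-1}\quad\text{a.e.}$$

We deduce it from a statement with no dynamics in it. Give the space $\mathcal E=V_1\times\mathbb R\times B$ the measure $dy\,dt\,d\nu(b)$. We view $(y,t,b)$ as the **edge** from $y$ to $y+tv_b$.

**Proposition 6.2.** *Let $\beta:B\to\mathbb P(V_2)$ be measurable, with $\beta_*\nu$ atomless. Let $\Psi_j:V_1\to V_2$ be measurable maps whose level sets are null. Suppose that*
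$$\angle\big([\Delta_{tv_b}\Psi_j(y)],\,\beta(b)\big)=o(1)\quad\text{on }\mathcal E, \tag{6.1}$$
*where the angle is taken to be $\pi/2$ if the increment vanishes. Then there is a linear map $L:V_1\to V_2$ with $Lb=\beta(b)$ for $\nu$-a.e. $b$.*

### 6.1. Proof of Theorem 6.1 assuming Proposition 6.2

By Lemma 5.1(c), there are $s_j\to\infty$ with $\int_{s_j-j}^{s_j+j}\mathrm{err}(s)\,ds\to0$. Put $r_j=e^{-s_j}$. Then
$$\angle\big([F(x,r_jtv_b)],\,\beta_x(b)\big)=o(1)\quad\text{on }X_1\times\mathbb R\times B.$$
Since $m_1$ is translation invariant, the same holds on $X_1\times\mathcal E$ with $x$ replaced by $x+r_jy$. By (L), we also have $\angle(\beta_{x+r_jy}(b),\beta_x(b))=o(1)$.

Define the magnified maps $\Psi_{x,j}(y)=F(x,r_jy)$. Their level sets are null, because $\psi$ is nonsingular. The vectors
$$\Delta_{tv_b}\Psi_{x,j}(y)\qquad\text{and}\qquad F(x+r_jy,\,r_jtv_b)$$
agree modulo $\mathbb Z^{n_2}$. Both are $o(1)$ by Lemma 4.2(b), so they are equal with probability tending to one. Thus
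$$\angle\big([\Delta_{tv_b}\Psi_{x,j}(y)],\,\beta_x(b)\big)=o(1)\quad\text{on }X_1\times\mathcal E.$$

Pass to a subsequence that converges a.e. By Fubini's theorem, (6.1) then holds for a.e. $x$. Proposition 6.2 gives a linear map $L_x$ with $L_xb=\beta_x(b)$ for a.e. $b$.

Since $(\beta_x)_*\nu$ is proper, $L_x$ is onto, so $n_1\ge n_2$. The same argument applied to $\psi^{-1}$ gives $n_2\ge n_1$. Hence $L_x$ is invertible, and we normalize it so that $|\det L_x|=1$.

Suppose that $L'$ is another such map. Then $\nu$-a.e. $b$ is an eigenline of $L_x^{-1}L'$. As $\nu$ is proper, this operator is a scalar, and $L'=\pm L_x$.

So $L_x$ is unique up to sign, and can be chosen measurably. The required identity follows from this uniqueness and Lemma 5.1(a). ∎

### 6.2. Proof of Proposition 6.2

Write $n=n_1$ and $Q=[0,1]^n$. Since $\nu$ is proper, the vectors $v_{b_1},\dots,v_{b_n}$ form a basis for $\nu^n$-a.e. tuple.

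A point of $V_1\times(\mathbb R\times B)^n$ describes a **path** of $n$ consecutive edges, running from $y$ to $y+\sum t_iv_{b_i}$. The map sending a path to its $i$-th edge is nonsingular. The map sending a path to its pair of endpoints carries the measure class onto the Lebesgue class of $V_1\times V_1$.

**Step 1: normalization.** Hypothesis (6.1) is unchanged if we translate or rescale the values of $\Psi_j$. We may therefore assume that
$$\text{on }Q,\text{ each coordinate of }\Psi_j\text{ has median }0,\text{ and }|\Psi_j|\text{ has median }1. \tag{6.2}$$
We claim that $\Psi_j=O(1)$ on $V_1$.

Use a product probability measure on $\mathcal E$, and let $R>10$. Consider the event
$$|\Psi_j(y+tv_b)|\le|\Psi_j(y)|/R.$$
On this event, the direction of $\Delta_{tv_b}\Psi_j(y)$ is within $2/R$ of $[\Psi_j(y)]$. By (6.1), outside a set of probability tending to zero, $\beta(b)$ is then within $3/R$ of $[\Psi_j(y)]$.

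The line $[\Psi_j(y)]$ is independent of $b$. So the upper limit of the probability of the event is at most
$$\sup_{\ell\in\mathbb P(V_2)}\nu\{b:\angle(\beta(b),\ell)\le3/R\}.$$
This tends to zero as $R\to\infty$, because $\beta_*\nu$ is atomless and $\mathbb P(V_2)$ is compact.

Reversing edges preserves the measure on $\mathcal E$. Thus $h_j=\log|\Psi_j|$ satisfies $\Delta_{tv_b}h_j(y)=O(1)$ on $\mathcal E$. Summing along paths gives
$$h_j(y')-h_j(y)=O(1)\quad\text{on }V_1\times V_1.$$
By (6.2), $h_j\le0$ on at least half of $Q$. The claim follows.

**Step 2: parallelograms.** By Step 1, $\Delta_{tv_b}\Psi_j(y)=O(1)$ on $\mathcal E$. By (6.1), its distance from the line $\beta(b)$ is therefore $o(1)$.

Consider, as a function of $(y,t,b,t',b')$, the second difference
$$\Delta_{t'v_{b'}}\Delta_{tv_b}\Psi_j(y).$$
It is a difference of two increments along edges of direction $b$, so it lies within $o(1)$ of $\beta(b)$. By symmetry it also lies within $o(1)$ of $\beta(b')$. These two lines are distinct for a.e. $(b,b')$. Hence the second difference is $o(1)$.

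Now write $v=\sum_iv_i$ and $w=\sum_kw_k$, with $v_i=t_iv_{b_i}$ and $w_k=t'_kv_{b'_k}$ as in a path. Then
$$\Delta_w\Delta_v\Psi_j(y)=\sum_{i,k=1}^n\Delta_{w_k}\Delta_{v_i}\Psi_j\Big(y+\sum_{i'<i}v_{i'}+\sum_{k'<k}w_{k'}\Big).$$
Each term is $o(1)$, and the triple $(y,v,w)$ ranges over $V_1^3$ with the Lebesgue class. So $\Delta_w\Delta_v\Psi_j(y)=o(1)$ on $V_1^3$.

**Step 3: the limit.** By Lemma A.1, there are affine maps $\alpha_j$ with $\Psi_j-\alpha_j=o(1)$. Their coefficients are bounded, since $\Psi_j=O(1)$. Along a subsequence, $\Psi_j$ therefore converges in measure to an affine map $y\mapsto Ly+z$.

If $L=0$, then (6.2) gives both $z=0$ and $|z|=1$. So $L\ne0$, and $Lv_b\neq0$ for a.e. $b$ because $\nu$ is proper.

Both endpoint maps $\mathcal E\to V_1$ are nonsingular, so $\Delta_{tv_b}\Psi_j(y)\to tLv_b$ in measure on $\mathcal E$. Now (6.1) gives $Lb=\beta(b)$ for a.e. $b$. ∎

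## 7. Proof of Theorem 1.1

Write $V=\mathbb R^n$, let $\mathrm{pr}:V\to\mathbb T^n$ be the projection, and let $|E|$ denote Lebesgue measure.

### 7.1. An affine piece

**Lemma 7.1.** *There are a set $E\subset V$ with $|E|>0$ and an invertible affine map $\alpha:V\to V$ such that $\psi\circ\mathrm{pr}=\mathrm{pr}\circ\alpha$ on $E$.*

*Proof.* Let $\mathcal G=\mathrm{SL}_n(\mathbb R)\ltimes V$. Its quotient
$$\mathcal X=\mathcal G/(\mathrm{SL}_n(\mathbb Z)\ltimes\mathbb Z^n)$$
has finite volume, and is the space of translates of unimodular lattices in $V$. We identify $\mathbb T^n$ with the set of translates of $\mathbb Z^n$.

Define $\Theta(x)=L_x^{-1}\psi(x)\in\mathcal X$. By Theorem 6.1, $\Theta(\gamma x)=\pm\gamma\Theta(x)$.

By Lemma 3.1(c), there is a finitely generated $\Gamma_0<\Gamma_1$ whose Zariski closure $\mathbf G$ is connected, semisimple, without compact factors, and irreducible on $V\otimes\mathbb C$. It acts ergodically on $\mathbb T^n$ by Lemma 3.1(b). The measure
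$$\tfrac12\sum_\pm(\mathrm{id},\pm\Theta)_*m_1$$
on $\mathcal X\times\mathcal X$ is invariant under the diagonal action of $\Gamma_0$. It has an ergodic component $\sigma$ that projects to $m_1$ and is carried by the points $(x,\pm\Theta(x))$.

By Theorem 3.3, $\sigma$ is carried by one orbit of its stabilizer $S<\mathcal G\times\mathcal G$. Hence it is carried by countably many orbits of the identity component $S^0$.

The first projection of $S^0$ preserves $\mathbb T^n$ and is connected, so it consists of translations. It contains all translations, since countably many of its orbits carry $m_1$. A one-parameter subgroup of $S$ with trivial first projection preserves the finite fibers of $\sigma$. It therefore fixes their points, and is trivial because stabilizers in $\mathcal G$ are discrete.

Consequently, the Lie algebra of $S$ is the graph of a Lie algebra homomorphism
$$(\theta_1,\theta_2):V\to\mathfrak{sl}_n(\mathbb R)\ltimes V,$$
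where $V$ is abelian. As $\Gamma_0<S$, both $\theta_1$ and $\theta_2$ are $\Gamma_0$-equivariant, and hence $\mathbf G$-equivariant.

The space $\theta_1(V)$ consists of commuting matrices and is normalized by $\mathbf G$. It has finitely many joint eigenspaces in $V\otimes\mathbb C$, and the connected group $\mathbf G$ preserves each of them. By irreducibility, $\theta_1(V)$ consists of scalars. These have trace zero, so $\theta_1=0$. By Schur's lemma, $\theta_2$ is a real scalar $a$.

Some $S^0$-orbit has positive $\sigma$-measure. Hence there is $\Theta_0\in\mathcal X$ such that
$$\pm L_{\mathrm{pr}(v)}^{-1}\,\psi(\mathrm{pr}(v))=\Theta_0+av$$
for a set of $v\in V$ of positive measure.

On this set the lattice $L_{\mathrm{pr}(v)}^{-1}\mathbb Z^n$ is constant, so $L_{\mathrm{pr}(v)}$ takes countably many values. Restrict to a subset $E$ of positive measure on which the matrix and the sign are constant. On $E$, the map $\psi\circ\mathrm{pr}$ is induced by an affine map with linear part $\pm aL$. Finally $a\neq0$, since $\psi$ is nonsingular. ∎

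### 7.2. From a piece to the whole torus

**Lemma 7.2.** *Let $\Gamma$ be admissible, let $\widetilde\Gamma=\mathbb Z^n\rtimes\Gamma$ act affinely on $V$, and let $|E|>0$. Then the elements $g$ with $|gE\cap E|>0$ generate $\widetilde\Gamma$.*

*Proof.* Let $H$ be the subgroup they generate, let $\bar H$ be its image in $\Gamma$, and put $Z=HE$. Then $|gZ\cap Z|=0$ for every $g\notin H$.

It follows that the sets $\gamma\,\mathrm{pr}(Z)$, for $\gamma\in\Gamma/\bar H$, are essentially disjoint. They have equal positive measure, so $\bar H$ has finite index in $\Gamma$. By Lemma 3.1(b), the $\bar H$-invariant set $\mathrm{pr}(Z)$ is conull. Hence $\bar H=\Gamma$.

The group $D=H\cap\mathbb Z^n$ is now $\Gamma$-invariant. So it is either zero or of finite index in $\mathbb Z^n$.

If $D=0$, then $\mathrm{pr}$ is essentially injective on $Z$, so $Z$ has finite measure. For independent uniform points $z,z'\in Z$, the law of $[z-z']$ is then a $\Gamma$-invariant probability on $\mathbb P(V)$. This contradicts Lemma 3.1(a).

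So $V/D$ is a torus, on which $H$ acts ergodically by Lemma 3.1(b). Thus $Z$ is conull in $V$, and $H=\widetilde\Gamma$. ∎

*Proof of Theorem 1.1.* Theorem 6.1 gives $n_1=n_2$. Take $E$ and $\alpha(v)=Mv+q$ from Lemma 7.1. By (4.1), after removing a null set from $E$,
$$v'\in\widetilde\Gamma_1v\iff\alpha(v')\in\widetilde\Gamma_2\,\alpha(v)\qquad(v,v'\in E).$$

Let $g\in\widetilde\Gamma_1$ satisfy $|gE\cap E|>0$. Since $\widetilde\Gamma_2$ is countable, there is $g'\in\widetilde\Gamma_2$ such that $\alpha g=g'\alpha$ on a set of positive measure. These are affine maps, so they agree everywhere.

Lemma 7.2 now gives $\alpha\widetilde\Gamma_1\alpha^{-1}\subset\widetilde\Gamma_2$. The same argument with $\alpha(E)$ gives the reverse inclusion. We read off three consequences.

- Comparing the translation subgroups gives $M\mathbb Z^n=\mathbb Z^n$.
- Comparing the linear parts gives $M\Gamma_1M^{-1}=\Gamma_2$.
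- Evaluating $\alpha\gamma\alpha^{-1}$ at $0$ gives $q-\lambda q\in\mathbb Z^n$ for all $\lambda\in\Gamma_2$.

Thus $x\mapsto Mx+q$ is a conjugacy of the toral actions. The set on which $\psi(x)\in\Gamma_2(Mx+q)$ is $\Gamma_1$-invariant and contains $\mathrm{pr}(E)$, so it is conull.

On $A_1$ the map $\psi$ is therefore a bijection made of countably many measure preserving pieces. Hence $m_1(A_1)=m_2(A_2)$. ∎

### 7.3. Proofs of the corollaries

*Proof of Corollary 1.2.* The last assertion of Theorem 1.1 says that the fundamental group is trivial. The theorem also shows that the group of affine maps $\mathrm{Fix}(\Gamma)\rtimes N(\Gamma)$ surjects onto $\mathrm{Out}(\mathcal R_\Gamma)$. An affine map that preserves almost every orbit agrees with an element of $\Gamma$ on a set of positive measure, and hence everywhere. So the kernel is $\Gamma$.

For $\mathrm{SL}_2(\mathbb Z)$ and $\mathrm{GL}_2(\mathbb Z)$, the only fixed point is $0$ and the normalizer is $\mathrm{GL}_2(\mathbb Z)$. ∎

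*Proof of Corollary 1.3.* The Fourier transform identifies $L(\mathbb Z^n\rtimes\Gamma)$ with $L^\infty(\mathbb T^n)\rtimes\Gamma^{\mathsf T}$. The transposed group $\Gamma^{\mathsf T}$ is again admissible.

The group $\Gamma_1$ is non-amenable by Lemma 3.1(a). As a subgroup of a hyperbolic group, it is weakly amenable and bi-exact. Popa and Vaes [PV14] proved that for such a group, the crossed product by any free ergodic probability measure preserving action has a unique Cartan subalgebra up to unitary conjugacy.

By [FM77], an isomorphism as in the statement therefore yields a stable orbit equivalence between the actions of $\Gamma_1^{\mathsf T}$ and $\Gamma_2^{\mathsf T}$, with $m_2(A_2)/m_1(A_1)=t$. Theorem 1.1 gives the conclusion. The converse is clear. ∎

## Appendix A. Almost affine maps

**Lemma A.1.** *Let $\Psi_j:\mathbb R^n\to\mathbb R^m$ be measurable, with $\Delta_w\Delta_v\Psi_j(y)=o(1)$ on $(\mathbb R^n)^3$. Then there are affine maps $\alpha_j$ with $\Psi_j-\alpha_j=o(1)$.*

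*Proof.* We may take $m=1$. Put $Q=[0,1]^n$ and
$$\|f\|_R=\int_{[-R,R]^n}\min(1,|f|).$$
We use the following property of a median $D$ of $f$ on $Q$: for every number $a$,
$$|f(y)-a|\ge|D-a|\quad\text{for at least half of the points }y\in Q. \tag{A.1}$$

Let $D_j(v)$ be the least median of $\Delta_v\Psi_j$ on $Q$. This is a measurable function of $v$. The hypothesis says that
$$\Delta_v\Psi_j(y')-\Delta_v\Psi_j(y)=o(1)\quad\text{on triples }(v,y,y').$$
By (A.1), it follows that
$$\Delta_v\Psi_j(y)-D_j(v)=o(1)\quad\text{on pairs }(y,v). \tag{A.2}$$

**Uniformity in $v$.** Fix $R\geq1$ and $0<\varepsilon<1/4$. Call $v\in[-2R,2R]^n$ good if $\|\Delta_v\Psi_j-D_j(v)\|_{2R}<\varepsilon$. For large $j$, by (A.2), the points that are not good have measure less than $1/2$.

Hence every $v\in[-R,R]^n$ is a sum $v'+v''$ of good points with $v'\in Q$. The identity
$$\Delta_{v'+v''}\Psi_j(y)=\Delta_{v'}\Psi_j(y)+\Delta_{v''}\Psi_j(y+v') \tag{A.3}$$
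shows that $\|\Delta_v\Psi_j-a\|_R<2\varepsilon$, where $a=D_j(v')+D_j(v'')$. By (A.1), $|D_j(v)-a|<4\varepsilon$. Therefore, for every $R$,
$$\sup_{v\in[-R,R]^n}\|\Delta_v\Psi_j-D_j(v)\|_R\to0.$$
Using (A.3) once more, we obtain
$$\varepsilon_j(R):=\sup_{v,w\in[-R,R]^n}|D_j(v+w)-D_j(v)-D_j(w)|\to0. \tag{A.4}$$

**Comparison with a linear map.** Fix $j$ with $\varepsilon_j(2)<\infty$. Being measurable, $D_j$ is bounded on $[-2,2]^n$ outside a set of measure less than $1/2$. Splitting $v=v'+v''$ as before shows that $D_j$ is bounded on $Q$.

Let $L_j$ be the linear map that agrees with $D_j$ on the standard basis, and put $E_j=D_j-L_j$. Then $E_j$ satisfies (A.4) and vanishes on the basis vectors.

For $v\in Q$, the vector $2v$ is the sum of a point of $Q$ and at most $n$ distinct basis vectors. Hence
$$2|E_j(v)|\le\sup_Q|E_j|+(n+1)\,\varepsilon_j(2).$$
The supremum is finite, so $\sup_Q|E_j|\le(n+1)\varepsilon_j(2)$. Translating by basis vectors and using (A.4), we see that $E_j\to0$ uniformly on compact sets.

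Now (A.2) gives
$$(\Psi_j-L_j)(y')-(\Psi_j-L_j)(y)=o(1)\quad\text{on pairs }(y,y').$$
Let $z_j$ be a median of $\Psi_j-L_j$ on $Q$. By (A.1), the maps $\alpha_j=L_j+z_j$ have the required property. ∎
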